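\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\z}{\mathfrak z}
\newcommand{\CC}{\mathbb C}
\newcommand{\U}{\mathrm U}
\newcommand{\Sr}{\mathrm S}
\newcommand{\Lc}{\mathcal L}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sm}{\mathsf m}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\di}{\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\hc}{hc}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{section}
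\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{\Large\bf Segal--Sugawara vectors for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach a sequence of Segal--Sugawara vectors to every dominant coweight of a simple Lie algebra, by a product formula which is the same in all types. We calculate the Harish-Chandra images of these vectors and select from them generators of the center at the critical level. This gives explicit complete sets in all types, including $F_4$, $E_6$, $E_7$ and $E_8$. We also show that a conjecture of Yakimova on symmetric invariants holds in types $E_6$ and $E_7$ and fails in types $F_4$ and $E_8$.
\end{abstract}

\section{Introduction}

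Let $\g$ be a complex simple Lie algebra of rank $n$ with dual Coxeter number $h^\vee$. Normalize its invariant form so that long roots have square length $2$, and let $\wh\g=\g[t,t^{-1}]\oplus\CC K$ be the corresponding affine Kac--Moody algebra. The \emph{vacuum module at the critical level} is the $\wh\g$-module $V\cong\U(t^{-1}\g[t^{-1}])$ freely generated by a vector $1$ subject to $\g[t]\,1=0$ and $K=-h^\vee$. Its $\g[t]$-invariants are called \emph{Segal--Sugawara vectors}. They form a commutative subalgebra $\z(\wh\g)$ of $\U(t^{-1}\g[t^{-1}])$, stable under the derivation $T=-d/dt$. Feigin and Frenkel \cite{ff} proved that there exist vectors $S_1,\dots,S_n$ such that the elements $T^rS_i$, $r\geqslant0$, freely generate $\z(\wh\g)$. Such a family is a \emph{complete set of Segal--Sugawara vectors}. They also identified $\z(\wh\g)$ with the classical $\mathcal W$-algebra of the Langlands dual Lie algebra ${}^L\g$; see \cite{f} for an exposition.

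Explicit complete sets have so far been constructed type by type. Type $A$ was treated in \cite{cm,ct}, types $B$, $C$, $D$ in \cite{m13}, and type $G_2$ in \cite{mrr}. The Harish-Chandra images in types $B$, $C$, $D$ were found in \cite{mm}; see also the book \cite{mbook}. Yakimova \cite{y} obtained formulas in types $B$, $C$, $D$ and $G_2$ from the symmetrization map. Her method needs basic invariants with a special property, and she conjectured that these exist in all exceptional types. Molev \cite{m20} wrote the vectors of all classical types as sums over partitions, and the orthogonal and symplectic formulas have since been extended to orthosymplectic superalgebras \cite{mn,mnr}. To our knowledge, no explicit complete set was known in types $F_4$, $E_6$, $E_7$ or $E_8$.

In this paper we give one formula for all simple Lie algebras. For each dominant coweight $\mu$ it produces Segal--Sugawara vectors $S^\mu_m$, $m\geqslant0$, and one fundamental coweight (two in type $D$) is enough to get a complete set (Theorem~\ref{thm:main}). For minuscule $\mu$ the formula collapses to a sum over partitions. This includes the permanent-type formulas of \cite{m20} and extends them to $E_6$ and $E_7$. Types $G_2$, $F_4$ and $E_8$ are covered by a second short formula, in which $\mu$ is the coroot of the highest root (Corollary~\ref{cor:short}). For every $\mu$, the generating series of the Harish-Chandra images is a matrix coefficient of the fundamental solution of the Miura oper (Theorem~\ref{thm:hc}). In the last section we settle Yakimova's conjecture.

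The construction combines several known ideas. Gaiotto and Witten \cite[Sec.~8.2]{gw} build central vertex operators, representing Hecke operators, from spectral flow operators at the critical level. Hecke operators satisfy the differential equations of opers \cite{efk}. Our series is modelled on a product of two such operators, although the proofs do not use this interpretation. Its factors have the form of the rank one factors of the extremal projector \cite{ast} and of the dynamical Weyl group \cite{ev,tv}. We apply them one wall at a time, as in the constructions of singular vectors in \cite{mff,mal}, and we order them as in the lexicographic chains of \cite{lp}.

\section{Segal--Sugawara vectors}

\subsection{Generators of $\z(\wh\g)$}\label{subsec:gen}

Fix a triangular decomposition $\g=\n_-\oplus\h\oplus\n_+$, and choose root vectors with $[e_\al,e_{-\al}]=\al^\vee$. The simple roots $\al_i$, fundamental weights $\om_i$ and fundamental coweights $\om_i^\vee$ are labelled as in Bourbaki. Let $\rho$ be the half-sum of the positive roots, $\theta$ the highest root and $w_0$ the longest element of the Weyl group $W$. We will often use the identity
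\begin{equation}\label{killing}
\sum_{\be>0}\be(y)\,\be=h^\vee(y,\cdot\,),\qquad y\in\h .
\end{equation}

Write $X[r]=X\ot t^r$ and grade $V=\bigoplus_mV_m$ by $\deg X[-r]=r$. Let $\ol V=\prod_mV_m$, with the product topology. All elements of $\g((t^{-1}))$ act continuously on $\ol V$, and
\begin{equation}\label{comm}
[X\ot f,X'\ot g]=[X,X']\ot fg-h^\vee(X,X')\res(f'g),
\end{equation}
where $\res$ is the coefficient of $t^{-1}$. Rational functions are expanded at $t=\infty$, so for them $\res$ is the sum of all finite residues. Put
\[
z=\frac{t}{t-1}=1+t^{-1}+t^{-2}+\cdots,\qquad
z^\mu=\exp(\mu\ot\log z)=\exp\sum_{r\geqslant1}\frac{\mu[-r]}{r}\quad(\mu\in\h).
\]
For a positive root $\al$ and an integer $l$ define the operator
\begin{equation}\label{B}
B_{\al,l}=\sum_{j\geqslant0}\frac{(-1)^j}{j!\,\bigl(\rho(\al^\vee)+1\bigr)_j}\,
(e_{-\al}\ot z^{-l})^j\,(e_\al\ot z^{l})^j ,
\end{equation}
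where $(p)_j=p(p+1)\cdots(p+j-1)$. The element $e_\al\ot z^l$ is nilpotent on each finite-dimensional quotient $\ol V/\prod_{m>N}V_m$, so the sum is finite on each of these quotients.

Let $\mu$ be a nonzero dominant coweight and set $d=2\rho(\mu)$. There are $d$ pairs $(\al,l)$ with $\al>0$ and $0\leqslant l<\al(\mu)$. Order them by the lexicographic order of the vectors
\[
\frac1{\al(\mu)}\bigl(l,\al(\om_1^\vee),\dots,\al(\om_n^\vee)\bigr).
\]
Define $S^\mu_m\in V_m$ by
\begin{equation}\label{S}
S^\mu=\sum_{m\geqslant0}\frac{S^\mu_m}{m!}=\Bigl(\,\prod_{(\al,l)}B_{\al,l}\Bigr)\,z^\mu\,1,
\end{equation}
with the pairs increasing from left to right. Each $S^\mu_m$ is a finite expression, and $S^\mu_0=1$.

\begin{thm}\label{thm:main}
{\rm(i)} For every $\g$, $\mu$ and $m$, the element $S^\mu_m$ belongs to $\z(\wh\g)$.

{\rm(ii)} If $\g$ is not of type $D$, take $\mu$ from the table
\[
\begin{array}{c|cccccccc}
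\g&A_n&B_n&C_n&E_6&E_7&E_8&F_4&G_2\\ \hline
\mu&\om_1^\vee&\om_1^\vee&\om_n^\vee&\om_6^\vee&\om_7^\vee&\om_8^\vee&\om_1^\vee&\om_2^\vee
\end{array}
\]
Then the elements $S^\mu_m$, with $m$ running over the degrees of the basic invariants of $\g$, form a complete set of Segal--Sugawara vectors. In type $D_n$ a complete set consists of the $S^{\om_1^\vee}_m$ with $m=2,4,\dots,2n-2$, together with $S^{\om_n^\vee}_n$.
\end{thm}

Part (ii) will be proved in Sec.~\ref{subsec:complete}. For part (i) we need a calculation in rank one.

\begin{lem}\label{lem:one}
Let $E=e_\al\ot z^l$ and $F=e_{-\al}\ot z^{-l}$, and put
\[
E_1=e_\al\ot z^l(1-t),\quad F_1=e_{-\al}\ot z^{-l}(1-t),\quad
H_1=\al^\vee\ot(1-t)-l\,h^\vee(e_\al,e_{-\al}).
\]
Suppose that $v\in\ol V$ satisfies $E_1v=Ev$, $F_1v=0$ and $H_1v=pv$ with $p>0$. Set $b_j=(-1)^j/\bigl(j!\,(p)_j\bigr)$ and $v'=\sum_jb_jF^jE^jv$. Then
\[
E_1v'=0,\qquad F_1v'=Fv',\qquad H_1v'=(p-2)v'.
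\]
\end{lem}

\begin{proof}
Since $z'/z=1/t-1/(t-1)$, relation \eqref{comm} gives
\begin{gather*}
[E_1,F]=[E,F_1]=H_1,\qquad [E_1,E]=[F_1,F]=0,\\
[H_1,E]=2E_1,\qquad [H_1,F]=-2F_1.
\end{gather*}
Hence $E_1E^jv=E^{j+1}v$, $H_1E^jv=(p+2j)E^jv$ and $F_1E^jv=-j(p+j-1)E^{j-1}v$. Commuting through $F^j$ we get
\begin{align*}
F_1F^jE^jv&=-j(p+j-1)F^jE^{j-1}v,\\
H_1F^jE^jv&=(p+2j)F^jE^jv+2j^2(p+j-1)F^{j-1}E^{j-1}v,\\
E_1F^jE^jv&=F^jE^{j+1}v+j(p+2j)F^{j-1}E^jv+j^2(j-1)(p+j-1)F^{j-2}E^{j-1}v.
\end{align*}
Multiply by $b_j$, sum over $j$ and use $b_{j-1}=-j(p+j-1)b_j$. The first two lines give the claims for $F_1$ and $H_1$. In the third, the coefficient of $F^jE^{j+1}v$ is
\[
(j+1)\,b_{j+1}\bigl(-(p+j)+(p+2j+2)-(j+2)\bigr)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(i)}]
Let $y$ be a point of the real span of the coroots. Denote by $\n_y$ the span of the elements $X\ot f$ such that $X\in\g$ has weight $\be$ (a root or zero), $f\in\CC[t,t^{-1},(t-1)^{-1}]$, and
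\begin{equation}\label{orders}
\ord_{t=0}f>-\be(y),\qquad \ord_{t=1}f>\be(y).
\end{equation}
Any element satisfying the weak forms of these inequalities normalizes $\n_y$. Indeed, a central term could only arise from opposite weights. In that case $fg$ vanishes at $0$ and $1$, so $f'g$ is a polynomial and has no residue.

Suppose that no root takes an integer value at $y$, and put $\La_y=-\sum_{\be>0}\lfloor\be(y)\rfloor\,\be$. We say that $v\in\ol V$ is \emph{adapted} to $y$ if
\[
\n_yv=0,\qquad h[0]\,v=0,\qquad \bigl(h\ot(1-t)\bigr)v=\La_y(h)\,v\qquad(h\in\h).
\]
This condition depends only on the alcove containing $y$.

Take $x=\epsilon\,\om_1^\vee+\dots+\epsilon^n\om_n^\vee$ with $\epsilon>0$ small, and let $y=x-\tau\mu$ as $\tau$ decreases from $1$ to $0$. This path meets exactly the hyperplanes $\al(y)=-l$ with $\al>0$ and $0\leqslant l<\al(\mu)$, at the distinct times $\tau=(l+\al(x))/\al(\mu)$. So it meets them in the order in which the factors of \eqref{S} are applied. We will show that each partial product is adapted to the current point $y$.

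Conjugation by $z^\mu$ takes $e_\be\ot f$ to $e_\be\ot fz^{\be(\mu)}$. For a polynomial $f$ we have $\res(f'\log z)=f(1)-f(0)$, and hence
\[
z^{-\mu}(h\ot f)\,z^\mu=h\ot f+h^\vee(h,\mu)\bigl(f(0)-f(1)\bigr).
\]
Now $\n_x\subset\g[t]$, and $\La_{x-\mu}=h^\vee(\mu,\cdot\,)$ by \eqref{killing}. Therefore $z^\mu1$ is adapted to $x-\mu$.

Let the path cross the hyperplane $\al(y)=-l$ at $y_0$, and let $y_-$ and $y_+$ be nearby points before and after the crossing. In the notation of Lemma~\ref{lem:one},
\[
\n_{y_-}=\n_{y_0}\oplus\CC(E-E_1)\oplus\CC F_1,\qquad
\n_{y_+}=\n_{y_0}\oplus\CC E_1\oplus\CC(F-F_1),
\]
and $\La_{y_+}=\La_{y_-}-\al$. A vector $v$ adapted to $y_-$ satisfies the hypotheses of the lemma with $p=\La_{y_-}(\al^\vee)-l\,h^\vee(e_\al,e_{-\al})$, once we check that
\begin{equation}\label{p}
p=\rho(\al^\vee)+1 .
\end{equation}
To see this, put $s(a)=a-\lfloor a\rfloor-\frac12$, which is odd and periodic on the non-integers. By \eqref{killing},
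\[
\La_y=\rho-h^\vee(y,\cdot\,)+\sum_{\be>0}s\bigl(\be(y)\bigr)\be .
\]
Evaluate this on $\al^\vee$ and let $y\to y_0$ from the side of $y_-$. The second term tends to $l\,h^\vee(e_\al,e_{-\al})$, and the summand with $\be=\al$ tends to $1$. The other summands tend to $\frac12\sum s(\be(y_0))\,\be(\al^\vee)$, taken over all roots $\be\ne\pm\al$. This is zero, because the reflection in $\al$ changes $\be(y_0)$ by an integer and changes the sign of $\be(\al^\vee)$. This proves \eqref{p}.

Thus the vector $v'$ of the lemma is $B_{\al,l}v$. It has weight zero, and it is annihilated by $\n_{y_0}$, since $E$ and $F$ normalize $\n_{y_0}$. If $\al(h)=0$, then $h\ot(1-t)$ commutes with $E$ and $F$. Together with the lemma, this shows that $v'$ is adapted to $y_+$.

We conclude that $S^\mu$ is adapted to $x$. As $\La_x=0$, this gives
\[
h[1]\,S^\mu=0,\qquad e_{-\al}[1]\,S^\mu=0,\qquad e_\al[1]\,S^\mu=e_\al[0]\,S^\mu\qquad(h\in\h,\ \al>0).
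\]
Assume by induction that $S^\mu_{m-1}\in\z(\wh\g)$. Then these relations show that $S^\mu_m$ is annihilated by $\g[1]$, and hence by $t\g[t]$. For an orthonormal basis $X_a$ of $\g$, the Sugawara operator
\[
\sum_a\Bigl(X_a[0]^2+2\sum_{r>0}X_a[-r]X_a[r]\Bigr)
\]
commutes with $\wh\g$ at the critical level and annihilates $1$. So it is zero on $V$. Hence the Casimir element of $\g$ annihilates $S^\mu_m$. Since $V_m$ is finite-dimensional, $S^\mu_m$ is $\g$-invariant, and therefore lies in $\z(\wh\g)$.
\end{proof}

The same induction describes the behaviour of $S^\mu$ under changes of coordinate. For $\vp\in t\,\CC[t]$ let $D_\vp$ be the operator on $V$ and $\ol V$ defined by $D_\vp1=0$ and $[D_\vp,X\ot f]=X\ot\vp f'$.

\begin{prop}\label{prop:cov}
If $\vp(0)=\vp(1)=0$, then $D_\vp S^\mu=\frac d2\bigl(\vp'(0)+\vp'(1)\bigr)S^\mu$.
\end{prop}

\begin{proof}
Write $\vp=t(t-1)\psi$ and put $\kappa=\vp'(0)+\vp'(1)=\psi(1)-\psi(0)$. We have $\vp z'/z=-\psi$, and so
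\[
z^{-\mu}D_\vp\,z^\mu=D_\vp-\mu\ot\psi+\tfrac12h^\vee(\mu,\mu)\,\kappa .
\]
Hence $z^\mu1$ is an eigenvector of $D_\vp$ with eigenvalue $\frac\kappa2\sum_{\al>0}\al(\mu)^2$. At the crossing $(\al,l)$, the operator $D_\vp+\frac l2\,\al^\vee\ot\psi$ commutes with $E$ and $F$. On a vector adapted to $y$, the element $\al^\vee\ot\psi$ acts by $-\kappa\La_y(\al^\vee)$. Since $\La_y(\al^\vee)$ drops by $2$ at the crossing, $B_{\al,l}$ lowers the eigenvalue of $D_\vp$ by $l\kappa$. The final eigenvalue is
\[
\kappa\sum_{\al>0}\Bigl(\frac{\al(\mu)^2}2-\binom{\al(\mu)}2\Bigr)=\frac{\kappa d}2 .\qedhere
\]
\end{proof}

\subsection{Minuscule coweights and the highest root}

The coweights in Theorem~\ref{thm:main}\,(ii) are minuscule, except in types $E_8$, $F_4$ and $G_2$, where $\mu=\theta^\vee$. In both cases the product \eqref{S} can be shortened.

Let $\Av$ be the $\g$-equivariant projection of a finite-dimensional $\g$-module onto its invariants, applied to $\ol V$ degree by degree. For a partition $\la=(\la_1,\dots,\la_\ell)$ of $m$ with $\ell$ nonzero parts, let $c_\la$ be the number of permutations of cycle type $\la$. Regard $\Sr^\ell(\g)$ as the space of symmetric tensors, and let $P[-\la]$ be the image of $P\in\Sr^\ell(\g)$ under the map
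\[
X_1\ot\dots\ot X_\ell\mapsto X_1[-\la_1]\cdots X_\ell[-\la_\ell].
\]

\begin{cor}\label{cor:short}
If $\mu$ is minuscule, then
\begin{equation}\label{minus}
S^\mu_m=\sum_{\la\,\vdash m}c_\la\,P^\mu_\ell[-\la],\qquad P^\mu_\ell=\Av(\mu^\ell)\in\Sr^\ell(\g)^\g .
\end{equation}
For $\mu=\theta^\vee$ and any $\g$,
\begin{equation}\label{theta}
S^{\theta^\vee}=\Av\Biggl(\exp\Bigl(\sum_{r\geqslant1}\frac{\theta^\vee[-r]}r\Bigr)
\sum_{j\geqslant0}\frac1{j!\,(h^\vee)_j}\Bigl(\sum_{r\geqslant0}e_{-\theta}[-r]\Bigr)^j e_\theta[-1]^j\,1\Biggr).
\end{equation}
\end{cor}

\begin{proof}
We have $S^\mu=\Av S^\mu$ by Theorem~\ref{thm:main}\,(i), while $\Av B_{\al,0}=\Av$. If $\mu$ is minuscule, then all pairs have $l=0$. So $S^\mu=\Av(z^\mu1)$, and expanding the exponential gives \eqref{minus}.

If $\mu=\theta^\vee$, the only pair with $l\neq0$ is $(\theta,1)$, and it stands on the right. So $S^\mu=\Av(B_{\theta,1}z^\mu1)=\Av(z^\mu B_{\theta,-1}1)$. It remains to note that $\rho(\theta^\vee)+1=h^\vee$ and $(e_\theta\ot z^{-1})^j1=(-1)^je_\theta[-1]^j1$.
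\end{proof}

A closed formula for the invariants $P^\mu_\ell$ is given in \eqref{symbol} below.

\section{Harish-Chandra images}

\subsection{Matrix coefficients of the Miura oper}

Put $\pi=\U(t^{-1}\h[t^{-1}])$. The Harish-Chandra map $\hc:V\to\pi$ is the projection along the sum of the right ideal of $\U(t^{-1}\g[t^{-1}])$ generated by $t^{-1}\n_+[t^{-1}]$ and the left ideal generated by $t^{-1}\n_-[t^{-1}]$. We extend it to the degree completions. Define an $\h^*$-valued series $\chi(u)$ and scalar series $Y_h(u)$, all with coefficients in $\pi$, by
\[
\langle\chi(u),h\rangle=\sum_{r\geqslant1}h[-r]\,u^{r-1},\qquad
Y_h(u)=\exp\sum_{r\geqslant1}\frac{h[-r]}r\,u^r\qquad(h\in\h).
\]
Write $Y_i=Y_{\al_i^\vee}$. The coefficients of the positive powers of $u$ in $Y_1,\dots,Y_n$ freely generate $\pi$. Introduce derivations $Q_i$ (the screening operators) and $D_\vp$ of $\pi$ by
\begin{equation}\label{QD}
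Q_i\,\chi(u)=Y_i(u)\,\al_i,\qquad
D_\vp\,\chi(u)=-\bigl(\vp(u)\chi(u)\bigr)'-\vp''(u)\,\rho .
\end{equation}

We use the Feigin--Frenkel theorem in the following form \cite{ff}, \cite[Chs~6--8]{f}, \cite[Ch.~13]{mbook}. \emph{The map $\hc$ is an algebra isomorphism of $\z(\wh\g)$ onto $\bigcap_i\ker Q_i$, and this isomorphism commutes with the operators $D_\vp$, $\vp\in t\,\CC[t]$.} Conventions in the literature differ by the substitution $\chi\mapsto-\chi$. In ours, the quadratic vector for $\mathfrak{sl}_2$ has image proportional to $\om_1^\vee[-1]^2-\om_1^\vee[-2]$.

The Lie algebra ${}^L\g$ has Cartan subalgebra $\h^*$ and Chevalley generators $\sE_i,\sF_i$, with simple roots $\al_i^\vee$ and $[\sE_i,\sF_i]=\al_i$. Put $\sF=\sum_i\sF_i$ and complete it to the principal $\mathfrak{sl}_2$-triple $(\sE,2\rho,\sF)$, where
\begin{equation}\label{ci}
2\rho=\sum_ic_i\al_i,\qquad \sE=\sum_ic_i\sE_i .
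\end{equation}
Let $L(\mu)$ be the irreducible ${}^L\g$-module with highest weight $\mu$ and highest vector $v$. Let $v^*$ be a nonzero functional supported on the lowest weight space. Then $\langle v^*,\sF^dv\rangle\neq0$ by $\mathfrak{sl}_2$-theory.

\begin{thm}\label{thm:hc}
Let $w(u)$ be the power series with coefficients in $L(\mu)\ot\pi$ determined by
\begin{equation}\label{ode}
w'(u)=\bigl(\sF+\chi(u)\bigr)\,w(u),\qquad w(0)=v .
\end{equation}
Then
\[
\sum_{m\geqslant0}\hc(S^\mu_m)\,\frac{u^m}{m!}=\frac{d!}{u^d}\,\frac{\langle v^*,w(u)\rangle}{\langle v^*,\sF^dv\rangle}.
\]
\end{thm}

The proof has three steps. We write $\hc(S^\mu)$ as an integral over $d$ points. Proposition~\ref{prop:cov} forces it to be a combination of iterated integrals. The screening operators then determine the coefficients. For the second step we need a lemma.

\begin{lem}\label{lem:derham}
Let $\Lc$ be integration against a compactly supported measure on $\CC^d$. Suppose that
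\begin{equation}\label{div}
\Lc\Bigl(\sum_{j=1}^d\frac{\di}{\di u_j}\bigl(\vp(u_j)P\bigr)\Bigr)=0
\end{equation}
for all $P\in\CC[u_1,\dots,u_d]$ and all $\vp\in u(u-1)\CC[u]$. Then on polynomials $\Lc$ is a linear combination of the $d!$ integrals over the simplices $1>u_{\sigma(1)}>\dots>u_{\sigma(d)}>0$.
\end{lem}

\begin{proof}
By continuity, \eqref{div} holds for all entire functions $P$. Let $Z$ be the union of the hyperplanes $u_j=0$, $u_j=1$ and $u_j=u_k$. Let $\Omega^q_Z$ be the coherent sheaf of holomorphic $q$-forms whose pull-back to each of these hyperplanes is zero.

The radial homotopy centered at a point preserves all hyperplanes through that point. So the Poincar\'e lemma shows that $\Omega^\bullet_Z$ resolves the extension by zero of the constant sheaf on $\CC^d\setminus Z$. By Cartan's Theorem~B,
\[
\Gamma(\Omega^d)/{\rm d}\,\Gamma(\Omega_Z^{d-1})\cong H^d(\CC^d,Z;\CC).
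\]
The pair $(\CC^d,Z)$ retracts onto its real part, so the dimension of this space is the number of bounded chambers of the real arrangement. These chambers are the $d!$ simplices in the statement. The integrals over them are linearly independent, and they vanish on ${\rm d}\,\Gamma(\Omega_Z^{d-1})$ by Stokes' theorem. Hence they form a basis of the dual of the quotient.

It remains to show that $\Lc$ vanishes on ${\rm d}\,\Gamma(\Omega_Z^{d-1})$, where top forms are identified with functions. This space consists of the divergences of the entire vector fields $\sum_j\xi_j\,\di/\di u_j$ tangent to all the hyperplanes. For such a field $\xi_j=u_j(u_j-1)\eta_j$, with $\eta_j$ entire and $\eta_j=\eta_k$ on the hyperplane $u_j=u_k$. Solve the system $\eta_j=\sum_{r=0}^{d-1}P_ru_j^r$ by Cramer's rule. The numerators are divisible by the Vandermonde determinant, so the $P_r$ are entire. Thus the divergence is a sum of expressions of the form occurring in \eqref{div}.
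\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hc}]
By homogeneity it is enough to prove the identity at $u=1$ in the completion of $\pi$. Write $\mu-w_0\mu=\sum_in_i\al_i^\vee$, so that $\sum_in_i=d$. Fix a sequence $i_1,\dots,i_d$ containing each index $i$ exactly $n_i$ times.

\medskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{measure}
\hc(S^\mu)=Y_{w_0\mu}(1)\;\Lc\bigl(Y_{i_1}(u_1)\cdots Y_{i_d}(u_d)\bigr),
\end{equation}
where $\Lc$ is integration against a compactly supported measure on $\CC^d$, symmetric in variables $u_j$ having the same index $i_j$.

With $E,F$ as in Lemma~\ref{lem:one} and $p=\rho(\al^\vee)+1\geqslant2$, the beta integral gives
\[
B_{\al,l}=\int_0^1\!\oint_{|\zeta|=1}\exp(-\sigma\zeta^{-1}F)\exp(\zeta E)\,\frac{{\rm d}\zeta}{2\pi{\rm i}\,\zeta}\;(p-1)(1-\sigma)^{p-2}\,{\rm d}\sigma .
\]
Let $G$ be the simply connected group with Lie algebra $\g$. Then $S^\mu$ is an average, over a compact set of parameters, of vectors $g\,1$, where $g\in G[[t^{-1}]]$ is a product of such exponentials and $z^\mu$.

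Consider $g$ in a finite-dimensional $\g$-module whose weights take values in $[a,b]$ on $\mu$. Its matrix entries are linear combinations of powers $z^k$ with $a\leqslant k\leqslant b$. To see this, apply $g$ to a weight vector, expand, and attach the number $k-\tau\nu(\mu)$ to a term $z^k\xi$ with $\xi$ of weight $\nu$. After the application of $z^\mu$ this number is zero at $\tau=1$. The operators $E$ and $F$ of the pair $(\al,l)$ do not change it at $\tau=l/\al(\mu)$, and these values of $\tau$ weakly decrease as the factors are applied. When $\tau$ decreases by $\delta$, the number changes by an amount in $[a\delta,b\delta]$. At $\tau=0$ it equals $k$, so $k\in[a,b]$.

Since $G$ fixes the vacuum vector, we may replace $g$ by $\tilde g=g\,g(\infty)^{-1}$, whose entries satisfy the same bound. This element lies in $\exp\bigl(t^{-1}\g[[t^{-1}]]\bigr)$. It has a Gauss decomposition $\tilde g=g_+g_0g_-$ with factors corresponding to $\n_+$, $\h$ and $\n_-$, and $\hc(\tilde g\,1)=g_0$.

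In the irreducible module with lowest weight $-\om_i$, the diagonal entry of $\tilde g$ at the lowest vector is $g_0^{-\om_i}$. Here we may take $a=-\om_i(\mu)$ and $b=a+n_i$, and all exponents $k$ lie in $a+\mathbb Z$. The entry equals $1$ at $t=\infty$. Therefore
\[
g_0^{-\om_i}=z^{-\om_i(\mu)}\prod_{j:\ i_j=i}\frac{t-u_j}{t-1}
\]
for some complex numbers $u_j$. They are the roots of a monic polynomial depending continuously on the parameters, so they are bounded. As $(t-u_j)/(t-1)=z\,(1-u_j/t)$, we find
\[
g_0=z^{w_0\mu}\prod_{j=1}^d(1-u_j/t)^{-\al^\vee_{i_j}}=Y_{w_0\mu}(1)\prod_{j=1}^dY_{i_j}(u_j).
\]
Averaging over the parameters and over the orderings of the roots gives \eqref{measure}.

\medskip\noindent\emph{Step 2.} Let $\vp(0)=\vp(1)=0$. Since $\rho(w_0\mu)=-d/2$, it follows from \eqref{QD} that
\[
D_\vp Y_{w_0\mu}(1)=\tfrac d2\bigl(\vp'(1)-\vp'(0)\bigr)Y_{w_0\mu}(1),\qquad
D_\vp Y_i=-(\vp Y_i)'+\vp'(0)\,Y_i .
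\]
Apply $D_\vp$ to \eqref{measure} and compare with Proposition~\ref{prop:cov}. The scalar terms cancel, and we obtain \eqref{div} for $P=Y_{i_1}(u_1)\cdots Y_{i_d}(u_d)$. The coefficients of the $Y_i$ are algebraically independent and $\Lc$ is symmetric, so \eqref{div} holds for all polynomials $P$.

For a word $\mathbf j=(j_1,\dots,j_k)$ put
\[
I_{\mathbf j}(u)=\int_{u>u_1>\dots>u_k>0}Y_{j_1}(u_1)\cdots Y_{j_k}(u_k)\,{\rm d}u_1\cdots{\rm d}u_k .
\]
By Lemma~\ref{lem:derham}, $\hc(S^\mu)$ is a linear combination of the products $Y_{w_0\mu}(1)I_{\mathbf j}(1)$, where $\mathbf j$ runs over the rearrangements of $(i_1,\dots,i_d)$. Note that the elements $I_{\mathbf j}(1)$ for the distinct rearrangements of any word are linearly independent, since the corresponding symmetrized measures live on disjoint sets.

\medskip\noindent\emph{Step 3.} Let $\tilde\g$ be the Lie algebra with the Chevalley presentation of ${}^L\g$ but without the Serre relations. Let $M$ be its Verma module with highest weight $\mu$ and highest vector $v$. It has the basis $\sF_{j_1}\cdots\sF_{j_k}v$, and the solution of \eqref{ode} in $M$ is
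\[
\tilde w(u)=\sum_{\mathbf j}Y_{\mu-\al^\vee_{j_1}-\dots-\al^\vee_{j_k}}(u)\,I_{\mathbf j}(u)\,\sF_{j_1}\cdots\sF_{j_k}v .
\]
By Step~2, $\hc(S^\mu)=\langle c,\tilde w(1)\rangle$ for a functional $c$ supported on the weight space $M_{w_0\mu}$. It is nonzero because $S^\mu_0=1$.

We have $Q_i\tilde w=Y_i\,\sE_i\tilde w$, because both sides solve
\[
X'=(\sF+\chi)X+Y_i\,\al_i\tilde w,\qquad X(0)=0 .
\]
As $Q_i\hc(S^\mu)=0$, we get $\langle c,\sE_i\tilde w(1)\rangle=0$. By the linear independence noted above, $c\circ\sE_i=0$ for all $i$.

Thus $c$ is a vector of the contragredient module $M^\vee$ annihilated by all $\sF_i$. The weights of $M^\vee$ are bounded above and have finite multiplicities, so the submodule generated by $c$ is finite-dimensional. By $\mathfrak{sl}_2$-theory the Serre relations hold on it, and so it is an irreducible ${}^L\g$-module. Its highest vector must be a multiple of the functional dual to $v$, since no other vectors of $M^\vee$ are annihilated by all $\sE_i$. Hence this submodule, and with it the line $\CC c$, is uniquely determined by the conditions $c\circ\sE_i=0$. The composition of $M\to L(\mu)$ with $v^*$ satisfies the same conditions. Therefore $\hc(S^\mu)$ is proportional to $\langle v^*,w(1)\rangle$, and the components of degree zero give the constant.
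\end{proof}

\subsection{Complete sets}\label{subsec:complete}

The image of $S^\mu_m$ in $\Sr^m(t^{-1}\g[t^{-1}])$ lies in $\Sr^m(\g[-1])$, and so it defines an invariant $P^\mu_m\in\Sr^m(\g)^\g$. For minuscule $\mu$ this agrees with the notation of \eqref{minus}. Setting $h[-r]=0$ for $r\geqslant2$ in Theorem~\ref{thm:hc}, we find its restriction to $\h^*$:
\begin{equation}\label{symbol}
P^\mu_m(\eta)=\binom{d+m}m^{-1}\frac{\langle v^*,(\sF+\eta)^{d+m}v\rangle}{\langle v^*,\sF^dv\rangle},\qquad\eta\in\h^*.
\end{equation}
Related formulas for Duistermaat--Heckman measures appear in \cite{bkk}. A family of $n$ of our vectors is complete if the corresponding invariants $P^\mu_m$ generate $\Sr(\g)^\g$; see e.g.\ \cite[Sec.~1.6]{y}.

Let $\h_j^*\subset\h^*$ be the eigenspace of $\ad\sE\,\ad\sF$ with eigenvalue $j(j+1)$. Its dimension is the multiplicity of $j$ as an exponent of $\g$.

\begin{prop}\label{prop:crit}
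For each exponent $j$, choose dominant coweights whose restrictions to $\h_j^*$ form a basis of the dual space of $\h^*_j$. Then the corresponding vectors $S^\mu_{j+1}$ form a complete set.
\end{prop}

\begin{proof}
Let $\mathfrak a=\bigoplus_j\mathfrak a_j$ be the centralizer of $\sE$ in ${}^L\g$, where $\ad\rho$ acts on $\mathfrak a_j$ by $j$. Then $(\ad\sF)^j$ maps $\mathfrak a_j$ isomorphically onto $\h_j^*$. By Kostant's theorem \cite{k}, restriction identifies the algebra of ${}^LN_+$-invariant polynomials on $\sF+{}^L\mathfrak b_+$ both with $\CC[\h^*]^W$ and with $\CC[\sF+\mathfrak a]$. The linear coordinates on $\mathfrak a_j$ have degree $j+1$ under this identification. The function $A\mapsto\langle v^*,A^{d+j+1}v\rangle$ is ${}^LN_+$-invariant. By \eqref{symbol} it is therefore enough to show that its linear part at $\sF$,
\begin{equation}\label{linear}
X\mapsto\sum_{a+b=d+j}\langle v^*,\sF^aX\,\sF^bv\rangle,\qquad X\in\mathfrak a_j,
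\end{equation}
is a nonzero multiple of $X\mapsto\langle(\ad\sF)^jX,\mu\rangle$.

The span $U$ of the vectors $\sF^bv$ is an irreducible $\mathfrak{sl}_2$-module of dimension $d+1$, and it is an isotypic component of $L(\mu)$. The functional $v^*$ factors through the equivariant projection $\pr$ onto $U$. The map $X\mapsto\pr X|_U$ from ${}^L\g$ to $\End U$ is $\mathfrak{sl}_2$-equivariant. Hence $\pr X|_U=\gamma(X)\,\sE^j$ for $X\in\mathfrak a_j$, with a linear form $\gamma$. So \eqref{linear} equals $\gamma(X)\sum\langle v^*,\sF^a\sE^j\sF^bv\rangle$, whereas
\[
\langle(\ad\sF)^jX,\mu\rangle\,v=(-1)^j\gamma(X)\,\sE^j\sF^jv .
\]
If $j>d$, both forms vanish. If $j\leqslant d$, both are nonzero multiples of $\gamma$. Indeed, $\sE^j\sF^jv\ne0$, and each $\langle v^*,\sF^a\sE^j\sF^bv\rangle$ is a nonnegative multiple of $\langle v^*,\sF^dv\rangle$, the multiple being positive for $j\leqslant b\leqslant d$.
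\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(ii)}]
Let $\eta=\sum_ib_i\al_i\in\h_j^*$, so that $b_i=\langle\eta,\om_i^\vee\rangle$. With $c_i$ as in \eqref{ci}, the eigenvalue equation reads
\begin{equation}\label{eigen}
c_i\sum_k\al_k(\al_i^\vee)\,b_k=j(j+1)\,b_i,\qquad i=1,\dots,n .
\end{equation}
If $b$ vanishes at a node of the Dynkin diagram and at all but one of its neighbours, then by \eqref{eigen} it vanishes at the remaining neighbour.

Outside type $D$ all exponents have multiplicity one, so we have to show that $\langle\eta,\mu\rangle=0$ implies $\eta=0$. In types $A$, $B$, $C$, $F_4$ and $G_2$ the diagram is a chain and $\mu$ corresponds to an end node, so this is immediate.

In type $E_n$ the condition $b_n=0$ gives $b_n=\dots=b_4=0$. The equation at node $2$ becomes $2c_2b_2=j(j+1)b_2$. Here $2c_2=44$, $98$, $272$ for $n=6,7,8$. The first two numbers are not of the form $j(j+1)$. The third is $16\cdot17$, and $16$ is not an exponent of $E_8$. Hence $b_2=0$, and then $b_3=b_1=0$.

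In type $D_n$ the condition $b_1=0$ gives $\eta\in\CC(\al_n-\al_{n-1})$. Since $2c_n=2c_{n-1}=n(n-1)$, this line is contained in $\h^*_{n-1}$, and $\om_n^\vee$ does not vanish on it. So we may take $\om_1^\vee$ for the exponents $1,3,\dots,2n-3$ and $\om_n^\vee$ for the additional exponent $n-1$.
\end{proof}

\begin{remark}
Take $\mu=\om_1^\vee$ for $\mathfrak{sl}_N$ or $\mathfrak o_N$, so that $d=N-1$ or $d=N-2$. The ratio in \eqref{symbol} is then the complete symmetric polynomial of degree $m$ in the weights of $L(\mu)$. Thus \eqref{minus} becomes
\[
\sum_{\la\,\vdash m}\binom{N+\ell-1}{\ell}^{-1}c_\la\,P(\la)\qquad\text{or}\qquad
\sum_{\la\,\vdash m}\binom{N+\ell-2}{\ell}^{-1}c_\la\,P(\la),
\]
where $P(\la)$ is the symmetrized $\la$-permanent of \cite{m20}. These are the vector $\psi_m$ of \cite[Thm~2.1]{m20}, projected to $\mathfrak{sl}_N$, and the orthogonal vector $\phi_m$ of \cite[Thm~2.3]{m20}. In types $E_6$ and $E_7$ the same formula holds with $d=16$ and $d=27$, and with \eqref{symbol} evaluated in the modules of dimensions $27$ and $56$.
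\end{remark}

\section{Symmetrization map}

Following \cite{y}, define a linear map $\sm:\Sr^k(\g)\to\End\g\ot\Sr^{k-3}(\g)$ by
\[
\sm(\xi^k)=(\ad\xi)^3\ot\xi^{k-3},\qquad\xi\in\g .
\]
Regard $\Sr^{k-2}(\g)\subset\g\ot\Sr^{k-3}(\g)$ as a subspace of the target by means of $\ad$. Yakimova constructs a Segal--Sugawara vector by symmetrization from every $H\in\Sr^k(\g)^\g$ such that
\begin{equation}\label{yak}
\sm^r(H)\in\Sr^{k-2r}(\g)\qquad\text{for all}\quad1\leqslant r<k/2 .
\end{equation}
She applies this to the classical types and $G_2$, and conjectures \cite[Introduction]{y} that for each exceptional $\g$ the algebra $\Sr(\g)^\g$ has generators satisfying \eqref{yak}.

\begin{thm}
Homogeneous generators of $\Sr(\g)^\g$ satisfying \eqref{yak} exist in types $E_6$ and $E_7$. They do not exist in types $E_8$ and $F_4$. More precisely, let $k=8$ in type $E_8$ and $k=12$ in type $F_4$. Then no nonzero $H\in\Sr^k(\g)^\g$ satisfies $\sm(H)\in\ad\g\ot\Sr^{k-3}(\g)$.
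\end{thm}

\begin{proof}
If $\mu$ is minuscule, then $(\ad\mu)^3=\ad\mu$, and so $\sm(\mu^k)=\mu^{k-2}$. Applying $\Av$ gives $\sm(P^\mu_k)=P^\mu_{k-2}$. In types $E_6$ and $E_7$ these invariants generate $\Sr(\g)^\g$ by Sec.~\ref{subsec:complete}. This proves the first claim.

Now let $\g$ be of type $E_8$ or $F_4$. Put $t_j(\xi)=\frac12\tr(\ad\xi)^j$. For $\xi\in\h$ and even $j$ this is $\sum_{\al>0}\al(\xi)^j$. There is no basic invariant of degree $4$, so $t_4=\gamma\,t_2^2$ for a constant $\gamma$. Let $\pr$ be the projection of $\End\g$ onto $\ad\g$ which is orthogonal for the trace form. Differentiating the identity $t_4=\gamma\,t_2^2$ gives $\pr\bigl((\ad\xi)^3\bigr)=\gamma\,t_2(\xi)\ad\xi$. Set
\[
R_j=t_j-\gamma\,t_2\,t_{j-2},\qquad j=6,8,10,\dots
\]

Pair $\Sr^k(\g)$ with polynomials of degree $k$ on $\g$ by $\langle\xi^k,q\rangle=q(\xi)$. For an invariant polynomial $q$ of degree $k-j$, the linear functional
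\[
A\ot\xi^{k-3}\mapsto\tfrac12\,q(\xi)\tr\bigl((A-\pr A)(\ad\xi)^{j-3}\bigr)
\]
vanishes on $\ad\g\ot\Sr^{k-3}(\g)$ and takes the value $\langle H,qR_j\rangle$ on $\sm(H)$. So if $\sm(H)\in\ad\g\ot\Sr^{k-3}(\g)$, then $H$ is orthogonal to the degree $k$ part of the ideal $J\subset\CC[\g]^\g$ generated by the $R_j$. The pairing of invariants is nondegenerate. It is therefore enough to show that $J$ contains all invariants of degree $k$.

\medskip\noindent\emph{Type $E_8$.} The invariants of degree $8$ form a space of dimension $2$. At $\om_8^\vee$ the nonzero values of the positive roots are $1$ and $2$, with multiplicities $56$ and $1$. At $\om_1^\vee$ the multiplicities are $64$ and $14$. Hence $\gamma=1/50$, and the pair $(t_2R_6,R_8)$ takes the values $168\,(12,1)$ and $1344\,(24,1)$ at these two points. So $t_2R_6$ and $R_8$ span the space.

\medskip\noindent\emph{Type $F_4$.} Use the standard coordinates, in which the roots are $\pm\varepsilon_i\pm\varepsilon_j$, $\pm\varepsilon_i$ and $\frac12(\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3\pm\varepsilon_4)$. Then $\gamma=5/54$. With $q=t_2/18$ we have the following values.
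\[
\begin{array}{c|c|c}
\xi&\text{multiplicities of the root values }1,2,3&(q^2R_6,\ qR_8,\ R_{10})\\ \hline
(1,1,0,0)&14,\ 1,\ 0&28\,(1,5,21)\\
(2,0,0,0)&8,\ 7,\ 0&56\,(4,10,21)\\
(2,1,1,0)&12,\ 6,\ 2&72\,(63,225,707)
\end{array}
\]
The three vectors in parentheses in the last column have determinant $490\neq0$. The invariants of degree $10$ form a space of dimension $3$, so they all lie in $J$. Hence $J$ contains all invariants of degree $12$ that are divisible by $t_2$.

The quotient of the degree $12$ invariants by these has dimension $2$. In it we have $t_6R_6\equiv t_6^2$ and $R_{12}\equiv t_{12}$. The ratio $t_6/t_2^3$ takes different values at the first two points of the table, so $t_6$ and $t_6^2$ are not divisible by the irreducible polynomial $t_2$. At $\xi=(1,{\rm i},0,0)$ we have $t_2=t_6=0$ and $t_{12}=-945/8$. Hence $t_6^2$ and $t_{12}$ are linearly independent in the quotient, and $J$ contains all invariants of degree $12$.

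In both types every set of homogeneous generators contains an element of degree $k$, and this element cannot satisfy \eqref{yak}.
\end{proof}

\end{document}
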